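\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Regularity and Conjugacy Classes of Totally Nonnegative Loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

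\begin{abstract}
Let $G$ be a simply connected quasi-simple group. We prove that a totally nonnegative loop in $G$ with nonconstant eigenvalues is regular semisimple at every non-real point, and we classify the conjugacy classes of these loops. This extends theorems of Kenyon--Okounkov--Sheffield and Kenyon--Okounkov on Harnack curves from type $A$ to all types.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected quasi-simple group over $\C$ with a pinning, and let $LG=G(\R[z,z^{-1}])$. Lusztig's construction \cite{L94}, applied to the affine Chevalley generators, gives a totally nonnegative monoid $LG_{\geq0}$. This paper asks which conjugacy classes meet this monoid. We first recall what is known for $G$ itself and for loops in type $A$.

\begin{itemize}
\item Totally positive elements of $G$ are regular semisimple. This is due to Gantmacher and Krein in type $A$ and to Lusztig \cite[Theorem 5.6]{L94} in general. He and Lusztig \cite{HL} proved that every regular semisimple class with positive eigenvalues occurs.
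\item Chen and Xie \cite{CX} determined the unipotent classes that meet $G_{\geq0}$. They are the classes that are regular in a Levi subgroup, as conjectured in \cite[\S9.2]{L19}.
\item Lam and Pylyavskyy \cite{LP} developed total positivity for loop groups of type $A$ and asked about the other types. In type $A$, the characteristic polynomial of a totally nonnegative loop defines the spectral curve of a dimer model \cite{FM}. Kenyon, Okounkov and Sheffield \cite{KOS} showed that such curves are Harnack curves. Kenyon and Okounkov \cite{KO} proved the converse, and parametrized Harnack curves by the tentacles and the areas of the holes of their amoebas. See \cite{GK,Ol,BCT} for general Newton polygons.
\end{itemize}

The spectral invariants of loops define integrable systems in every type \cite{Wi,FM}, but we know of no earlier description of their values on $LG_{\geq0}$ for general $G$. Let $V_i$ ($i\in I$) be the fundamental representations. Label the Dynkin diagram by signs $\epsilon_i$ so that adjacent vertices have opposite signs; the overall sign is fixed in \S\ref{sec:loop}. We prove the following.

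\begin{theorem*}
Let $g\in LG$, and suppose that the eigenvalues of $g(z)$ are not all constant. Then $g$ is conjugate under $G(\C(z))$ to an element of $LG_{\geq0}$ if and only if the following holds. For every $i\in I$ and every $z\in\C$ with $\epsilon_iz\notin\R_{\leq0}$, the operator $g(z)$ on $V_i$ has a simple eigenvalue whose modulus exceeds that of all the others, and this eigenvalue is positive when $\epsilon_iz>0$. Moreover, these conjugacy classes are in bijection with the admissible data of Definition \ref{def:adm}.
\end{theorem*}

In particular, for such a loop $g(z)$ is regular semisimple whenever $z\notin\R$, so the discriminant of $g$ has only real zeros. For real $z$, the element $g(z)$ is regular in a Levi subgroup of type $A_1\times\cdots\times A_1$. An element of $LG_{\geq0}$ has nonconstant eigenvalues exactly when it involves all the positive or all the negative generators. Along the way we show that all generalized minors of a totally nonnegative loop are real-rooted.

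The dimer arguments rely on planar graphs and plane curves, which are not available for general $G$. We use instead the fact that the Dynkin diagram is bipartite. It places the zeros of adjacent minors on opposite half-lines, which allows an interlacing argument (Section \ref{sec:inter}). The minimum principle then gives regularity (Section \ref{sec:reg}). For the converse, we prove an inequality that controls a spectrum in terms of its datum (Section \ref{sec:comp}). We realize the data with strict slopes by a continuity argument (Section \ref{sec:strict}) and the remaining ones by degeneration (Section \ref{sec:general}).

Several ideas are adapted from earlier work. The use of areas as coordinates, and the plan of combining properness with local surjectivity, come from \cite{KO}. The inequality of Section \ref{sec:comp} is modelled on the convex variational problem of Nekrasov and Okounkov \cite{NO}, which has an $ADE$ version in \cite{NP}. The zeros and residues in Section \ref{sec:inter} are essentially the monopole coordinates of \cite{FKMM}.

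\section{Preliminaries}

We collect the facts about total positivity and regular elements that we need, and then fix the signs in the loop group.

\subsection{Total positivity}
Let $(T,B^\pm,x_i,y_i;i\in I)$ be the pinning, with $x_i(b)=\exp(be_i)$ and $y_i(b)=\exp(bf_i)$. Let $U^\pm$ be the unipotent radical of $B^\pm$, and let $W$ be the Weyl group, with longest element $w_0$. Write $\alpha_i$ and $\omega_i$ for the simple roots and fundamental weights. Let $\ft_\R$ be the real span of the coroots and $T_{>0}=\exp\ft_\R$. The Killing form on $\fg$ is $(\,,)$.

For $i\neq j$ put $c_{ij}=-\alpha_i(\alpha_j^\vee)$, and write $i\sim j$ if $c_{ij}>0$. For $\xi\in\ft$ put $\xi_i=\omega_i(\xi)$. Then $\xi=\sum\xi_i\alpha_i^\vee$ and
\begin{equation}\label{eq:cartan}
\alpha_i(\xi)=2\xi_i-\sum_{j\sim i}c_{ij}\xi_j .
\end{equation}
If $\xi\in\ft_\R$ is dominant and nonzero, then all $\xi_i$ are positive.

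Put $\dot s_i=x_i(-1)y_i(1)x_i(-1)$ and define $\dot w$ by a reduced expression. Fix a highest weight vector $v_{\omega_i}\in V_i$ and put $v_{w\omega_i}=\dot wv_{\omega_i}$. If $\mu\in W\omega_i$ and $n=\mu(\alpha_j^\vee)\geq0$, the divided powers satisfy $f_j^{(n)}v_\mu=v_{s_j\mu}$ and $e_j^{(n)}v_{s_j\mu}=v_\mu$. Let $v_\mu^*(v)$ be the coefficient of $v_\mu$ in the weight decomposition of $v$. The \emph{generalized minors} are $\Delta_{\mu,\mu'}(g)=v_\mu^*(gv_{\mu'})$ for $\mu,\mu'\in W\omega_i$. We abbreviate $\Delta_{\mu,\omega_i}$ to $\Delta_\mu$.

Let $U^+_{>0}$ be the set of products of the $x_i(b)$, $b>0$, along a reduced expression of $w_0$, and define $U^-_{>0}$ likewise. We use the following results from \cite{L94,FZ}. They also apply to standard Levi subgroups.

\begin{itemize}
\item $U^+_{>0}$ is Zariski dense in $U^+$, has $1$ in its closure, and is stable under left and right multiplication by $x_i(b)$ for $b\geq0$. The same holds for $U^-_{>0}$ and $y_i(b)$.
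\item Each $v_\mu^*$ is positive on $U^-_{>0}v_{\omega_i}$, and by \cite[Theorem 8.7]{L94}
\begin{equation}\label{eq:K}
K_i:=\R_{>0}\,U^-_{>0}v_{\omega_i}=\R_{>0}\,U^+_{>0}v_{w_0\omega_i}.
\end{equation}
\item By \cite[Theorem 1.17]{FZ},
\begin{equation}\label{eq:FZ}
\Delta_{\omega_i}\Delta_{s_i\omega_i,s_i\omega_i}-\Delta_{s_i\omega_i}\Delta_{\omega_i,s_i\omega_i}=\prod_{j\sim i}\Delta_{\omega_j}^{c_{ij}}.
\end{equation}
\end{itemize}

\subsection{Regular elements}\label{sec:steinberg}
Let $\chi_i$ be the character of $V_i$ and $\chi=(\chi_i)_{i\in I}$. Define $\nabla_i(g)\in\fg$ by $(\nabla_i(g),\xi)=\operatorname{tr}(\xi g,V_i)$ for $\xi\in\fg$. It is fixed by $\Ad(g)$. Steinberg \cite{St} proved the following.
\begin{itemize}
\item The map $\chi$ induces an isomorphism $T/W\cong\C^I$. Centralizers of semisimple elements are connected.
\item An element $g$ is regular if and only if the $\nabla_i(g)$ are linearly independent. They then form a basis of the fixed space of $\Ad(g)$.
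\end{itemize}

We call an eigenvalue \emph{leading} if it is simple and its modulus exceeds that of all other eigenvalues. Every point of $\C^I$ is $\chi(t)$ for some $t\in T$ with $|\alpha_j(t)|\geq1$ for all $j$. The spectral radius of such a $t$ on $V_i$ is $|\omega_i(t)|$. There is a leading eigenvalue on $V_i$ if and only if $|\alpha_i(t)|>1$, and it is then $\omega_i(t)$.

\subsection{Basics on loop groups}\label{sec:loop}
Let $\theta$ be the highest root. Recall that $\gamma(\theta^\vee)\in\{0,1\}$ for every positive root $\gamma\neq\theta$. Choose $w_*\in W$ and $k\in I$ with $w_*\alpha_k=\theta$, and put $e_\theta=\Ad(\dot w_*)e_k$ and $f_\theta=\Ad(\dot w_*)f_k$. Define signs by $\epsilon_k=1$ and $\epsilon_i=-\epsilon_j$ for $i\sim j$. Put
\[
\zeta_i=\epsilon_iz,\qquad \Omega_i=\{z\in\C\mid\zeta_i\notin\R_{\leq0}\}.
\]

Let $\tilde I=I\sqcup\{0\}$, $\alpha_0=-\theta$, $e_0=zf_\theta$ and $f_0=z^{-1}e_\theta$. Put $x_0(b)=\exp(be_0)$ and $y_0(b)=\exp(bf_0)$. Up to a scalar there is one linear relation $\sum_{j\in\tilde I}n_j\alpha_j=0$, and we take all $n_j>0$. The monoid $LG_{\geq0}$ consists of the products
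\begin{equation}\label{eq:word}
g=t\,g_1\cdots g_m,\qquad t\in T_{>0},\quad g_p\in\{x_j(b),y_j(b)\mid j\in\tilde I,\ b>0\}.
\end{equation}

\begin{lemma}\label{lem:sign}
If $\mu\in W\omega_i$ and $n=\mu(\theta^\vee)\geq0$, then $e_0^{(n)}v_\mu=\zeta_i^nv_{s_\theta\mu}$ and $f_0^{(n)}v_{s_\theta\mu}=\zeta_i^{-n}v_\mu$.
\end{lemma}

\begin{proof}
The second formula follows from the first, and we may assume $n>0$. Let $\tilde s=\dot w_*\dot s_k\dot w_*^{-1}$, so that $\tilde sv_\mu=f_\theta^{(n)}v_\mu$. For $w$ with $w^{-1}\theta>0$, put $w'=s_\theta w$ and write $\tilde s\dot w=\dot w't_w$ with $t_w\in T$. Put $p_i(w)=\omega_i(t_w)$ and $d_i(w)=(w\omega_i)(\theta^\vee)$. We must show that $p_i(w)=\epsilon_i^{d_i(w)}$ for all $i$. This holds for $w=w_*$, where $t_w=1$.

The chambers in a half-space are connected by galleries. So it suffices to compare $w$ with $ws_j$ when $\gamma=w\alpha_j$ is positive and different from $\theta$. The root $s_\theta\gamma$ is positive if $\gamma(\theta^\vee)=0$ and negative if $\gamma(\theta^\vee)=1$. Hence $t_{ws_j}=s_j(t_w)\,\alpha_j^\vee(-1)^{\gamma(\theta^\vee)}$. Only $p_j$ and $d_j$ change, and
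\[
p_j(w)\,p_j(ws_j)=(-1)^{\gamma(\theta^\vee)}\prod_{i\sim j}p_i(w)^{c_{ji}}.
\]
The number $d=d_j(w)+d_j(ws_j)$ equals $\sum_{i\sim j}c_{ji}d_i(w)$ and is congruent to $\gamma(\theta^\vee)$ modulo $2$. Since $\epsilon_j^d=(-1)^d(-\epsilon_j)^d$, the claim holds for $w$ if and only if it holds for $ws_j$.
\end{proof}

\section{Main result}

This section defines the spectra and the data that occur in the classification. It also contains two lemmas for later use.

\subsection{The area map}
A \emph{spectrum} is a tuple $\mathbf a=(a_i)\in\R[z,z^{-1}]^I$, for example $\chi(g)$ with $g\in LG$. For $z\in\C^*$, let $F_i(z)$ be the logarithm of the spectral radius on $V_i$ of any element of $\chi^{-1}(\mathbf a(z))$. The eigenvalues are the roots of a monic polynomial over $\R[z,z^{-1}]$. So $F_i$ is continuous and subharmonic on $\C^*$, and $F_i(\bar z)=F_i(z)$. The vector $F=\sum F_i\alpha_i^\vee$ is dominant. It is bounded if and only if $\mathbf a$ is constant.

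\begin{definition}
A nonconstant spectrum $\mathbf a$ is \emph{Harnack} if, for all $i\in I$ and $z\in\Omega_i$, the elements of $\chi^{-1}(\mathbf a(z))$ have a leading eigenvalue $\lambda_i(z)$ on $V_i$, and $\lambda_i(z)>0$ when $\zeta_i>0$.
\end{definition}

\begin{theorem}\label{thm:reg}
The spectrum of any element of $LG_{\geq0}$ is constant or Harnack.
\end{theorem}

Let $\mathbf a$ be Harnack. Then $\lambda_i$ is an algebraic function, holomorphic and nonzero on the simply connected domain $\Omega_i$. Let $\phi_i$ be its logarithm. All logarithms on $\Omega_i$ are taken to be real for $\zeta_i>0$.

Write $z=e^\sigma$ with $\sigma$ in the strip $\Sigma=\{0\leq\Im\sigma\leq\pi\}$, and put $r=\Re\sigma$. By Puiseux expansion, $\phi=\sum\phi_i\alpha_i^\vee$ extends continuously from the interior to $\Sigma$. We have $\chi(\exp\phi)=\mathbf a$ and $\Re\phi=F$. There are $\nu^\pm,\tau^\pm\in\ft_\R$ and $c>0$ such that
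\begin{equation}\label{eq:asy}
\phi_i=\nu_i^\pm\log\zeta_i+\tau_i^\pm+O(e^{-c|r|})\qquad(r\to\pm\infty).
\end{equation}
We call $\nu^\pm$ the \emph{slopes}. Let $\partial_i$ be the side of $\Sigma$ on which $\zeta_i<0$. On the other side $\phi_i$ is real. On $\partial_i$ we define functions of $r$ by
\begin{equation}\label{eq:Nh}
N_i=\frac{\epsilon_i}{\pi}\Im\phi_i,\qquad h_i=\alpha_i(\Re\phi).
\end{equation}
For each integer $k$ with $\nu_i^-<k<\nu_i^+$, define the \emph{area}
\[
S_{ik}=\int_{\{N_i=k\}}h_i\,dr .
\]
The \emph{area map} is $\mathcal D(\mathbf a)=(\nu^\pm,\tau^\pm,(S_{ik}))$. In type $A$, the $S_{ik}$ are the areas of the holes of the amoeba.

\begin{definition}\label{def:adm}
An \emph{admissible datum} consists of $\nu^\pm,\tau^\pm\in\ft_\R$ with $\nu^+\neq\nu^-$, and of real numbers $S_{ik}\geq0$ for $i\in I$ and $k\in\Z\cap(\nu_i^-,\nu_i^+)$. We require that each affine function $l_i^\pm(r)=\alpha_i(r\nu^\pm+\tau^\pm)$
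\begin{enumerate}
\item is nonnegative for $\pm r\gg0$, and
\item is identically zero if $\nu_i^\pm\notin\Z$.
\end{enumerate}
\end{definition}

By (1), $\nu^+$ and $-\nu^-$ are dominant. Hence $\nu_i^-<\nu_i^+$ for all $i$.

\begin{lemma}\label{lem:basic}
Let $\mathbf a$ be Harnack, and let $M_i(r)$ be the mean of $F_i$ on $|z|=e^r$.
\begin{enumerate}
\item $N_i=M_i'$. It is continuous, nondecreasing, and tends to $\nu_i^\pm$ as $r\to\pm\infty$.
\item $h_i\geq0$, and $N_i(r)\in\Z$ whenever $h_i(r)>0$.
\item $\mathcal D(\mathbf a)$ is admissible.
\item If Harnack spectra $\mathbf a^{(n)}$ tend to $\mathbf a$ locally uniformly on $\C^*$, then each area $S_{ik}(\mathbf a)$ is the limit of the $S_{ik}(\mathbf a^{(n)})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Cauchy's theorem for $\phi_i$ on rectangles gives $M_i'=N_i$. The function $M_i$ is convex because $F_i$ is subharmonic. The limits follow from \eqref{eq:asy}.

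(2) We have $h_i\geq0$ since $F$ is dominant. If $h_i(r)>0$, then $e^{\phi_i}$ is the unique root of largest modulus of a real polynomial, so it is real.

(3) We have $h_i=l_i^\pm+o(1)$ as $r\to\pm\infty$, so both conditions follow from (1) and (2). If $\nu^+=\nu^-$, then both vanish and $F$ is bounded, which is excluded.

(4) The $F^{(n)}$ converge locally uniformly, hence so do the $h_i^{(n)}$ and $M_i^{(n)}$. By convexity, $N_i^{(n)}\to N_i$ pointwise. Choose $r',r''$ with $k-1<N_i(r')<k<N_i(r'')<k+1$. By (2), $S_{ik}=\int_{r'}^{r''}h_i\,dr$, and the same formula holds for $\mathbf a^{(n)}$ when $n$ is large.
\end{proof}

\begin{theorem}\label{thm:class}
The area map is a bijection from Harnack spectra to admissible data. Every Harnack spectrum is the spectrum of an element of $LG_{\geq0}$.
\end{theorem}

These two theorems imply the theorem of the introduction. Indeed, a loop with Harnack spectrum is a regular semisimple element of $G(\C(z))$. Two such loops with the same spectrum are conjugate over $\C(z)$, because the centralizer is a torus and torsors under tori over $\C(z)$ are trivial.

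To prove Theorem \ref{thm:class}, we show that $\mathcal D$ is injective and that every admissible datum equals $\mathcal D(\chi(g))$ for some $g\in LG_{\geq0}$. In that case we say that $g$ \emph{realizes} the datum.

\begin{example}
Let $G=SL_2$ and $\mathbf a=z+c+z^{-1}$. The Harnack condition says that $\mathbf a$ takes values in $[-2,2]$ only for $z<0$, which means $c\geq4$. Then $\nu^\pm=\pm\alpha^\vee$ and $\tau^\pm=0$. The only area is $S_{1,0}$, and it increases from $0$ to $\infty$ with $c$. On the other hand, for $t,b>0$ the loop
\[
x_1(b)\,x_0(1/tb)\,\alpha^\vee(t)\,y_0(1/t)\,y_1(1)
\]
has trace $z+c+z^{-1}$ with $c=t+(2+b+b^{-1})/t$. These values fill $[4,\infty)$.
\end{example}

\begin{remark}
We do not classify the loops with constant spectrum, which include the unipotent ones. Nor do we describe the fibres of $\chi$ on $LG_{\geq0}$; the corresponding question for dimers is answered in \cite{KO}.
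\end{remark}

\subsection{Two useful lemmas}
For $g$ as in \eqref{eq:word}, let $A_j$ be the largest parameter of a factor $x_j(b)$, with $A_j=0$ if there is none. Define $B_j$ in the same way using $y_j$.

\begin{lemma}\label{lem:compact}
\leavevmode
\begin{enumerate}
\item $\chi(g)$ is nonconstant if and only if all $A_j$ are positive or all $B_j$ are positive.
\item Suppose that $g$ varies so that $\chi(g(1))$ and $\chi(g(-1))$ stay bounded. Then $t$ stays in a compact subset of $T_{>0}$, and after conjugating each $g$ by an element of $T_{>0}$, all parameters stay bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
In type $A$ let $V_i$ be the standard representation. In the other types let $\omega_i$ be the highest short root, which is a fundamental weight. For $\mu\in W\omega_i$ and $j\in\tilde I$ we then have $|\mu(\alpha_j^\vee)|\leq1$ unless $\mu=\pm\alpha_j$.

Set $\zeta_i=1$. Let $C\subset V_i$ be the convex cone spanned by the $v_\mu$ and by the vectors $v_j^0=f_jv_{\alpha_j}=e_jv_{-\alpha_j}$ for $\alpha_j\in W\omega_i$. By Lemma \ref{lem:sign}, each $e_k$ with $k\in\tilde I$ sends each $v_\mu$ to zero or to one of these vectors. Also $e_jv_j^0=2v_{\alpha_j}$, and $e_kv_j^0=f_je_kv_{\alpha_j}$ for $k\neq j$, where $e_kv_{\alpha_j}$ is zero or some $v_\mu$. The same holds with $e$ and $f$ exchanged. So all $e_k$ and $f_k$ preserve $C$. The $v_\mu^*$ are nonnegative on $C$.

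Let $\rho$ be the spectral radius of $g$ on $V_i$. If $c>0$ and $g^nv_\mu\in cv_\mu+C$, then iteration gives $c\leq\rho^n$. Expanding the exponentials in \eqref{eq:word} shows $gv_\mu\in\mu(t)v_\mu+C$. Thus $\mu(t)\leq\rho$ for all $\mu\in W\omega_i$, which confines $t$ to a compact set. In the same way, if $n=-\mu(\alpha_j^\vee)>0$ and $\mu'=\mu+n\alpha_j$, then
\[
gv_\mu\in\mu'(t)A_j^nv_{\mu'}+C,\qquad gv_{\mu'}\in\mu(t)B_j^nv_\mu+C .
\]
So $A_jB_j$ is bounded in terms of $\rho$. Every $\mu$ admits a step $\mu\to\mu'$ of this kind, since a positive combination of the $\alpha_j^\vee$, $j\in\tilde I$, is zero. Hence there is a closed path of such steps. The total exponents of the $A_j$ along it are proportional to the $n_j$. Following the path in both directions, we see that $\prod A_j^{n_j}$ and $\prod B_j^{n_j}$ are bounded in terms of $\rho$.

For (2), choose a constant $M$ such that $A_jB_j<M^2$, $\prod(A_j/M)^{n_j}<1$ and $\prod(B_j/M)^{n_j}<1$. There are $\kappa_j\in(B_j/M,M/A_j)$ with $\prod\kappa_j^{n_j}=1$. Conjugation by the element $t'\in T_{>0}$ with $\alpha_j(t')=\kappa_j$ makes all parameters smaller than $M$.

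For (1), note that replacing $z$ by $cz$ with $c>0$ multiplies $A_0$ by $c$ and $B_0$ by $c^{-1}$. If $\chi(g)$ is constant, the bounds above force some $A_j$ and some $B_k$ to vanish. Conversely, let $A_j=0$. Up to $T_{>0}$-conjugacy, the loop $g(cz)$ is obtained from $g(z)$ by multiplying the parameters of the $y_j$ by a negative power of $c$. So $\chi(g)$ is bounded at $\infty$. Likewise, $B_k=0$ makes $\chi(g)$ bounded at $0$.
\end{proof}

\begin{lemma}\label{lem:realpts}
Let $g\in LG$ have Harnack spectrum, and let $z_0\in\C^*$. If $z_0\notin\R$, then $g(z_0)$ is regular semisimple. In general it is regular in a Levi subgroup of type $A_1\times\cdots\times A_1$. If all areas are positive, it is regular in $G$.
\end{lemma}

\begin{proof}
We may assume $z_0=e^{\sigma_0}$ with $\sigma_0\in\Sigma$. Put $t=\exp\phi(\sigma_0)$. We have $|\alpha_i(t)|>1$ unless $\epsilon_iz_0<0$, and vertices of equal sign are not adjacent. So the roots that are trivial on $t$ are the $\pm\alpha_i$ for $i$ in a set $J$ of pairwise non-adjacent vertices, and $J$ is empty if $z_0\notin\R$. Hence $g(z_0)$ is conjugate to some $t\prod_{i\in J}x_i(b_i)$. This proves the first two assertions.

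If $g(z_0)$ is not regular, then $b_i=0$ for some $i\in J$. Since $|\alpha_j(t)|>1$ for $j\sim i$, the generalized $\omega_i(t)$-eigenspace of $g(z_0)$ in $V_i$ is a plane, and $g(z_0)$ is scalar on it. This spectral subspace varies holomorphically with $z$. So the two eigenvalues on it differ by $O(z-z_0)$, and the function $q=\alpha_i(\phi-\phi(\sigma_0))$ is $O(\sigma-\sigma_0)$.

The Puiseux expansion of $q$ therefore starts with $c(\sigma-\sigma_0)^p$, where $p\geq1$ and $c\neq0$. Since $\Re q>0$ in the interior of $\Sigma$, we must have $p=1$ and $c$ purely imaginary. On $\partial_i$ we have $\Im\alpha_i(\phi)=2\pi\epsilon_iN_i$ by \eqref{eq:cartan}. Thus $N_i$ takes an integer value $k$ at $\Re\sigma_0$ and has nonzero derivative there. Hence $\nu_i^-<k<\nu_i^+$ and $S_{ik}=0$.
\end{proof}

\section{Interlacing}\label{sec:inter}

The aim of this section is the following theorem. Functions attached to the vertex $i$ are regarded as functions of $\zeta_i$, and zeros always mean zeros in $\C^*$. Put
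\[
P_i(g)=\Delta_{\omega_i}(g),\qquad m_i(g)=\Delta_{s_i\omega_i}(g)/P_i(g).
\]

\begin{theorem}\label{thm:roots}
Let $g\in LG_{\geq0}$ and $\mu,\mu'\in W\omega_i$. Then $\Delta_{\mu,\mu'}(g)$ has nonnegative coefficients in $\zeta_i$, and it either vanishes identically or has no zero in $\Omega_i$. If no $P_j(g)$ vanishes identically, then each $P_i(g)$ has only simple zeros.
\end{theorem}

\begin{definition}
A loop $g\in LG$ is \emph{interlacing} if the following holds for every $i$: the function $P_i(g)$ is positive on $(0,\infty)$, its zeros are simple and negative, and $m_i(g)$ has a negative residue at each of them.
\end{definition}

Left multiplication by $U^-(\R[z,z^{-1}])$ fixes $P_i$ and adds a Laurent polynomial to $m_i$. So it preserves interlacing, and so does left multiplication by $T_{>0}$.

\begin{lemma}\label{lem:transfer}
Let $g\in LG$. Suppose that, whenever $ws_i>w$, the ratio $\Delta_{ws_i\omega_i}(g)/\Delta_{w\omega_i}(g)$ is defined and is asymptotic, at each of $0$ and $\infty$, to a positive multiple of $1$ or of $\zeta_i$. If $\dot w^{-1}g$ is interlacing for one $w\in W$, then it is interlacing for all $w$.
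\end{lemma}

\begin{proof}
Let $ws_i>w$, and let $q$ be the ratio in the statement. Put $g'=\dot w^{-1}g$ and $g''=\dot s_i^{-1}g'$. We show that if one of $g',g''$ is interlacing, so is the other. We have
\[
q=P_i(g'')/P_i(g'),\qquad m_i(g')=q,\qquad m_i(g'')=-1/q .
\]
According as $g'$ or $g''$ is interlacing, partial fractions give
\[
q=c+c'\zeta_i+\sum_k\frac{c_k\zeta_i}{\zeta_i+p_k}\qquad\text{or}\qquad\frac1q=c+\frac{c'}{\zeta_i}+\sum_k\frac{c_k}{\zeta_i+p_k},
\]
with $c,c'\geq0$ and $c_k,p_k>0$. In both cases $q$ is positive on $(0,\infty)$, and it is constant or maps the upper half-plane to itself. Therefore $q$ and $-1/q$ have only simple real poles, with negative residues. In both cases $P_i(g')$ and $P_i(g'')$ have no common zero. So the interlacing condition at the vertex $i$ holds for both loops.

Now let $j\neq i$. Then $P_j(g')=P_j(g'')$. We claim that
\begin{equation}\label{eq:res}
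\Delta_{s_j\omega_j}(\dot s_i^{-1}h)\,\Delta_{\omega_i}(h)^{c_{ji}}=\Delta_{s_j\omega_j}(h)\,\Delta_{\omega_i}(\dot s_i^{-1}h)^{c_{ji}}
\end{equation}
for all $h\in G$ with $\Delta_{\omega_j}(h)=0$. This hypersurface is the closure of $B^-\dot s_jB^+$, and both sides transform in the same way under right multiplication by $B^+$. So we may take $h=u\gamma\dot s_j$, where $\gamma$ lies in the $SL_2$ of $\alpha_i$ and $u$ lies in the unipotent radical of the corresponding parabolic subgroup containing $B^-$. For such $h$, we have $\Delta_{\omega_i}(h)=\gamma_{11}$ and $\Delta_{s_j\omega_j}(h)=\gamma_{11}^{c_{ji}}$. Since $\dot s_i^{-1}h$ has the same form, \eqref{eq:res} follows.

Thus the residues of $m_j(g')$ and $m_j(g'')$ at a zero of $P_j$ are equal if $j\not\sim i$, and differ by the factor $q^{c_{ji}}$ if $j\sim i$. In the second case the zero has $\zeta_i=-\zeta_j>0$, so this factor is positive.
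\end{proof}

Let $\mathcal P$ be the set of interlacing loops $g$ such that, for every $i$, the top and bottom coefficients of $gv_{\omega_i}\in V_i[\zeta_i^{\pm1}]$ lie in $K_i$. This condition on the coefficients implies the hypothesis of Lemma \ref{lem:transfer}. Clearly $U^-_{>0}\subseteq\mathcal P$.

\begin{proposition}\label{prop:stable}
Let $j\in I$ and $b>0$. Then $\mathcal P$ is stable under left multiplication by $T_{>0}$, $x_j(b)$, $y_j(b)$, $U^+_{>0}x_0(b)$ and $U^-_{>0}y_0(b)$.
\end{proposition}

\begin{proof}
Let $g\in\mathcal P$. By \eqref{eq:K}, the set $K_i$ is stable under $T_{>0}$, $x_j(b)$ and $y_j(b)$. This settles $T_{>0}$ and $y_j(b)$. Since $\dot w_0^{-1}g$ is interlacing and $\dot w_0^{-1}U^+\dot w_0=U^-$, the loop $\dot w_0^{-1}x_j(b)g$ is interlacing. Hence $x_j(b)g\in\mathcal P$ by Lemma \ref{lem:transfer}.

Put $g'=x_0(b)g$. It is interlacing, because $x_0(b)\in U^-(\R[z])$. Write $gv_{\omega_i}=\zeta_i^{d'}v'+\cdots+\zeta_i^dv$ with $v,v'\in K_i$. For $\mu\in W\omega_i$ put $n(\mu)=\max(0,-\mu(\theta^\vee))$. Then $v_\mu^*e_0^{(n)}$ vanishes for $n>n(\mu)$, and it equals $\zeta_i^nv^*_{\mu+n\theta}$ for $n=n(\mu)$ by Lemma \ref{lem:sign}. So $\Delta_\mu(g')$ is asymptotic to a positive multiple of $\zeta_i^{d'}$ at $0$, and to a positive multiple of $\zeta_i^{d+n(\mu)}$ at $\infty$.

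Let $\mu=w\omega_i$ with $\gamma=w\alpha_i>0$. Then $n(\mu-\gamma)-n(\mu)\in\{0,1\}$. For $\gamma\neq\theta$ this holds because $\gamma(\theta^\vee)\in\{0,1\}$, and for $\gamma=\theta$ because $\mu(\theta^\vee)=1$. By Lemma \ref{lem:transfer}, $\dot w_0^{-1}g'$ is interlacing. Hence so is $\dot w_0^{-1}ug'$ for $u\in U^+_{>0}$. By the same lemma, $ug'\in\mathcal P$ once we check the condition on the coefficients.

The bottom coefficient of $ug'v_{\omega_i}$ is $uv'\in K_i$. The top one is $b^pu(\epsilon_if_\theta)^{(p)}v$, where $p=\omega_i(\theta^\vee)$. Let $L$ be the centralizer of $\theta^\vee$, a standard Levi subgroup with longest element $w_L$. Its root subgroups commute with $e_\theta$ and $f_\theta$, and $s_\theta w_L=w_0$. Only the component of $v$ in the top eigenspace of $\theta^\vee$ contributes. This component lies in
\[
\R_{>0}\,U^-_{L,>0}v_{\omega_i}=\R_{>0}\,U^+_{L,>0}v_{w_L\omega_i},
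\]
where we use \eqref{eq:K} for $L$. By Lemma \ref{lem:sign}, $(\epsilon_if_\theta)^{(p)}v\in\R_{>0}U^+_{L,>0}v_{w_0\omega_i}$, and $u$ maps this set into $K_i$.

The case $g'=y_0(b)g$ is symmetric. Now $\dot w_0^{-1}g'$ is interlacing. The function $\Delta_\mu(g')$ is asymptotic to positive multiples of $\zeta_i^{d'-\max(0,\mu(\theta^\vee))}$ at $0$ and of $\zeta_i^d$ at $\infty$. So $g'$ is interlacing by Lemma \ref{lem:transfer}. The bottom coefficient $b^p(\epsilon_ie_\theta)^{(p)}v'$ lies in $\R_{>0}U^+_{L,>0}v_{w_L\omega_i}=\R_{>0}U^-_{L,>0}v_{\omega_i}$. Hence $U^-_{>0}g'\subseteq\mathcal P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:roots}]
Insert into \eqref{eq:word} factors from $U^\pm_{>0}$ that tend to $1$. By Proposition \ref{prop:stable}, this exhibits $g$ as a limit of elements of $\mathcal P$ of bounded degree. On $\mathcal P$, each $\Delta_\mu$ has only negative zeros and nonnegative coefficients, by Lemma \ref{lem:transfer}. Hurwitz's theorem gives the first assertion for $\mu'=\omega_i$. The general case follows by another limit, since $v_{\mu'}$ is a limit of positive multiples of vectors $tuv_{\omega_i}$ with $t\in T_{>0}$ and $u\in U^-_{>0}$.

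Suppose that no $P_j(g)$ vanishes identically. The proof of Lemma \ref{lem:transfer} shows that $\Im m_i\geq0$ in the upper half-plane for loops in $\mathcal P$, hence also for $g$. So the poles of $m_i(g)$ are simple. At a zero of $P_i(g)$ the right side of \eqref{eq:FZ} is nonzero, so $\Delta_{s_i\omega_i}(g)\neq0$. Hence the zero is simple.
\end{proof}

\section{Regularity}\label{sec:reg}

We now deduce Theorem \ref{thm:reg} by applying Theorem \ref{thm:roots} to the powers of a loop.

\begin{lemma}\label{lem:harm}
For $g\in LG_{\geq0}$, the function $F_i$ of $\chi(g)$ is harmonic on $\Omega_i$.
\end{lemma}

\begin{proof}
Parametrize $u\in U^+_{>0}$ and $u'\in U^-_{>0}$ by a reduced expression of $w_0$, and let all parameters range over $[1,2]$. For $A\in\operatorname{End}V_i$, the function $Q_A=v_{\omega_i}^*(uAu'v_{\omega_i})$ is a polynomial in the parameters. The linear map $A\mapsto Q_A$ is injective, since $V_i$ is irreducible and $U^\pm_{>0}$ is Zariski dense in $U^\pm$.

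For nonzero complex polynomials $Q$ of bounded degree, $\int\log|Q|-\log\|Q\|$ is bounded. To see this, factor $Q$ in one variable and use induction on the number of variables. Hence
\[
\frac1n\int\log|Q_{g(z)^n}|=\frac1n\log\|g(z)^n\|+O(1/n).
\]
The right side is locally bounded on $\C^*$, uniformly in $n$, and tends to $F_i(z)$.

Now $Q_{g(z)^n}=P_i(ug^nu')$. For almost all values of the parameters this is not identically zero, and then it has no zero in $\Omega_i$ by Theorem \ref{thm:roots}. By Fubini's theorem the left side has the mean value property on $\Omega_i$. Hence so does $F_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Suppose that $\chi(g)$ is nonconstant. By \eqref{eq:cartan} and Lemma \ref{lem:harm}, the nonnegative function $\alpha_i(F)$ is superharmonic on $\Omega_i$. Suppose that it has a zero there. Then it vanishes identically, so $2F_i=\sum_{j\sim i}c_{ij}F_j$ on $\C^*$. The right side is harmonic on $-\Omega_i$. Thus $F_i$ is a nonnegative harmonic function on $\C^*$, and so it is constant. Since $F$ is dominant, $F$ is then bounded, a contradiction.

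Hence $\alpha_i(F)>0$ on $\Omega_i$, and the leading eigenvalue $\lambda_i$ exists there. Let $\zeta_i>0$, and let $\Pi$ be the spectral projection for $\lambda_i$. Choose $u,u'$ with $Q_\Pi\neq0$. Then $Q_{g^n}=\lambda_i^n(Q_\Pi+o(1))$, and this is nonnegative for all $n$ by Theorem \ref{thm:roots}. So $\lambda_i>0$.
\end{proof}

\section{Comparison with models}\label{sec:comp}

In this section we compare a Harnack spectrum with explicit approximations. This proves that $\mathcal D$ is injective and supplies the estimates for the last two sections.

Let $D$ be an admissible datum and put $S_i=\sum_kS_{ik}$. Its $i$-th \emph{staircase} assigns an interval to each $N\in[\nu_i^-,\nu_i^+]$. We put $\Gamma_i(\nu_i^-)=(-\infty,0]$, $\Gamma_i(\nu_i^+)=[S_i,\infty)$, and otherwise
\[
\Gamma_i(N)=\Big[\sum_{k<N}S_{ik},\ \sum_{k\leq N}S_{ik}\Big].
\]
It is monotone: $(H-H')(N-N')\geq0$ for $H\in\Gamma_i(N)$ and $H'\in\Gamma_i(N')$. If $D=\mathcal D(\mathbf a)$, then by Lemma \ref{lem:basic} the function $h_i$ has a primitive $H_i$ with
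\begin{equation}\label{eq:stair}
H_i(r)\in\Gamma_i(N_i(r))\quad\text{for all }r.
\end{equation}

\begin{definition}
A \emph{model} of $D$ is a function $\tilde\phi=\sum\tilde\phi_i\alpha_i^\vee$ of the form
\[
\tilde\phi_i=\nu_i^-\log\zeta_i+\tau_i^-+\sum_pb_{ip}\log(1+e^{-r_{ip}}\zeta_i).
\]
Here the sum is finite, $b_{ip}>0$, $r_{ip}\in\R$, $\sum_pb_{ip}=\nu_i^+-\nu_i^-$ and $\sum_pb_{ip}r_{ip}=\tau_i^--\tau_i^+$. Define $\tilde N_i$ and $\tilde h_i$ by \eqref{eq:Nh}. The model includes a choice of primitives $\tilde H_i$ of the $\tilde h_i$. Its \emph{error} is
\[
E=\sum_i\int_\R\dist\big(\tilde H_i(r),\Gamma_i(\tilde N_i(r))\big)\,dr .
\]
\end{definition}

A model satisfies \eqref{eq:asy} with $c=1$. The function $\tilde h_i$ has only logarithmic singularities. The step function $\tilde N_i$ rises from $\nu_i^-$ to $\nu_i^+$, with a jump $b_{ip}$ at $r_{ip}$.

\begin{proposition}\label{prop:comp}
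Let $\mathbf a$ be Harnack, and let $\tilde\phi$ be a model of $\mathcal D(\mathbf a)$ with error $E$. Then
\[
\iint_\Sigma|\phi-\tilde\phi|^2\leq CE,
\]
where $C$ depends only on $G$ and the slopes. Moreover, $\mathcal D$ is injective.
\end{proposition}

\begin{proof}
The difference $\phi-\tilde\phi$ decays exponentially at both ends of $\Sigma$. It is continuous apart from finitely many logarithmic singularities on the boundary. So its primitive $\psi$ with respect to $\sigma$ is continuous on $\Sigma$ and has a limit at each end.

On $\partial_i$ we have $d\Im\psi_i=\epsilon_i\pi(N_i-\tilde N_i)\,dr$, and on the other side $\Im\psi_i$ is constant. Comparing the two sides gives $\int(N_i-\tilde N_i)\,dr=0$. On $\partial_i$ we also have $\alpha_i(\Re\psi)=H_i-\tilde H_i$ up to a constant. The oriented boundary of $\Sigma$ runs along $\partial_i$ in the direction $-\epsilon_i$. Green's formula therefore gives
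\[
\iint_\Sigma|\phi-\tilde\phi|^2=\int_{\partial\Sigma}(\Re\psi,d\Im\psi)
=\frac\pi2\sum_i|\alpha_i^\vee|^2\int_\R(\tilde H_i-H_i)(N_i-\tilde N_i)\,dr .
\]
Let $H'$ be the point of $\Gamma_i(\tilde N_i)$ nearest to $\tilde H_i$. By \eqref{eq:stair} and monotonicity, $(H'-H_i)(N_i-\tilde N_i)\leq0$. So the last integrand is at most $(\nu_i^+-\nu_i^-)|\tilde H_i-H'|$. This proves the inequality.

The same computation applies when $\tilde\phi$ belongs to a second Harnack spectrum with the same datum. Then $E=0$ by \eqref{eq:stair}, so $\phi=\tilde\phi$.
\end{proof}

\section{Strict slopes}\label{sec:strict}

We call slopes $\nu^\pm$ \emph{strict} if they lie in the coroot lattice and $\pm\alpha_i(\nu^\pm)>0$ for all $i$. Fix strict slopes. Then every choice of $\tau^\pm$ and of nonnegative areas is admissible. In this section we realize all these data.

\subsection{A closed cell}
Regard the loops $z^{\nu^\pm}$ as elements of the affine Weyl group. Choose reduced expressions $s_{i_1}\cdots s_{i_p}$ of $z^{\nu^+}$ and $s_{j_1}\cdots s_{j_q}$ of $z^{\nu^-}$. Let $X\subseteq LG_{\geq0}$ be the set of products
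\[
t\,x_{i_1}(b_1)\cdots x_{i_p}(b_p)\,y_{j_1}(b_1')\cdots y_{j_q}(b_q')
\]
with $t\in T_{>0}$ and nonnegative parameters. Let $X^\circ$ be the part where all parameters are positive. Let $\mathcal A$ be the vector space of spectra such that the exponents of $a_i$ lie in $[\nu_i^-,\nu_i^+]$. We call the coefficients of $\zeta_i^{\nu_i^\pm}$ \emph{extreme}.

\begin{lemma}\label{lem:cell}
We have $\chi(X)\subseteq\mathcal A$. For $g\in X$, the spectrum $\chi(g)$ is Harnack with slopes $\nu^\pm$ if and only if its extreme coefficients are nonzero, and these are then $e^{\tau_i^\pm}$. For $g\in X^\circ$, the extreme coefficients of $\chi_i(g)$ and of $P_i(g)$ are nonzero.
\end{lemma}

\begin{proof}
Let $g\in X^\circ$. The Bruhat decomposition at $\infty$ gives $g=k_1z^{\nu^+}k_2$, where $k_1,k_2\in G(\C[[z^{-1}]])$ take values in $B^-$ at $\infty$. Let $\Pi_i$ be the projection of $V_i$ onto its highest weight line. Then $z^{-\nu_i^+}g$ tends to $k_1(\infty)\Pi_ik_2(\infty)$ on $V_i$ as $z\to\infty$. The trace of this operator and its highest weight entry both equal $\omega_i(k_1(\infty))\,\omega_i(k_2(\infty))\neq0$. The same argument applies at $0$, with $\nu^-$ and $B^+$. This proves the last assertion.

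By continuity, the entries of any $g\in X$ on $V_i$ have exponents in $[\nu_i^-,\nu_i^+]$. So $\chi(g)\in\mathcal A$, and the spectral radius is $O(|z|^{\nu_i^\pm})$ at the two ends. If the extreme coefficients of the traces are nonzero, these orders are attained, and Theorem \ref{thm:reg} applies. Conversely, if the slopes are $\nu^\pm$, then strictness gives $\chi_i(g)/\lambda_i\to1$ at $0$ and at $\infty$.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $D_n$ be data with slopes $\nu^\pm$ that are realized in $X$. Let $D$ be an admissible datum with arbitrary slopes. Suppose that
\begin{enumerate}
\item the $D_n$ have models $\tilde\phi^{(n)}$ of bounded error which converge, locally uniformly in the interior of $\Sigma$, to a model $\tilde\phi$ of $D$;
\item each area of $D$ is the limit of the corresponding areas of the $D_n$.
\end{enumerate}
Then $D$ is realized in $X$.
\end{lemma}

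\begin{proof}
Let $g_n\in X$ realize $D_n$. By Proposition \ref{prop:comp}, the holomorphic functions $\phi^{(n)}-\tilde\phi^{(n)}$ are bounded in $L^2(\Sigma)$. Hence the $\chi(g_n)=\chi(\exp\phi^{(n)})$ are bounded on a disc, and so they are bounded in $\mathcal A$. By Lemma \ref{lem:compact}, after conjugating and passing to a subsequence, we have $g_n\to g\in X$.

Let $F$ belong to $\chi(g)$. Fatou's lemma gives $F-\Re\tilde\phi\in L^2(\Sigma)$. So $\chi(g)$ is nonconstant, hence Harnack. By \eqref{eq:asy}, its slopes and its $\tau^\pm$ are those of $D$. Its areas are those of $D$ by Lemma \ref{lem:basic}(4).
\end{proof}

\subsection{Local surjectivity}

\begin{lemma}\label{lem:open}
Let $g\in X$ realize a datum with slopes $\nu^\pm$ and positive areas. Then $\chi(X)$ contains a neighbourhood of $\chi(g)$ in $\mathcal A$.
\end{lemma}

\begin{proof}
Omit the factors with zero parameter and write $g$ as in \eqref{eq:word}. We show that $\chi$, as a function of $t$ and the remaining parameters, is a submersion to $\mathcal A$.

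A linear form on $\mathcal A$ is the constant term of $\sum c_ia_i$, where $c_i$ is a Laurent polynomial with exponents in $[-\nu_i^+,-\nu_i^-]$. Suppose that it kills the image of the differential. Put $\eta=\sum c_i\nabla_i(g)\in\fg[z^{\pm1}]$ and $k_p=tg_1\cdots g_p$. We pair loops in $\fg$ by the constant term of the Killing form. Then $\eta\perp\ft$. Also, $\Ad(k_{p-1})^{-1}\eta$ is orthogonal to $e_j$ if $g_p=x_j(b)$, and to $f_j$ if $g_p=y_j(b)$.

Let $\fn^\pm=\operatorname{Lie}U^\pm+z^{\pm1}\fg[z^{\pm1}]$, where here $\fg[z^{\pm1}]$ stands for $\fg[z]$ or $\fg[z^{-1}]$ respectively. Since $\eta\perp\ft$, we can write $\eta=\eta^++\eta^-$ with $\eta^\pm\in\fn^\pm$. We claim that $\Ad(k_p)^{-1}\eta^\pm\in\fn^\pm$ for all $p$. This is clear for $p=0$. Assume it for $p-1$, and let $g_p=x_j(b)$. Since $\fn^+\perp e_j$, we have $\Ad(k_{p-1})^{-1}\eta^-\in\fn^-\cap e_j^\perp$. This space is the sum of the negative affine root spaces other than $\C f_j$, so it is stable under $x_j(\C)$, as is $\fn^+$. The case $g_p=y_j(b)$ is symmetric, and the claim follows.

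Take $p=m$. Since $\Ad(g)$ fixes $\eta$, it fixes both $\eta^+$ and $\eta^-$. By Lemma \ref{lem:realpts}, $g(z)$ is regular for all $z\in\C^*$. By \S\ref{sec:steinberg}, we get $\eta^\pm=\sum c_i^\pm\nabla_i(g)$ with Laurent polynomials $c_i^\pm$, and $c_i=c_i^++c_i^-$.

For $\Im z>0$, the element $\eta^+(z)$ is conjugate to $\sum c_i^+\nabla_i(\exp\phi)\in\ft$. As $z\to0$, $\eta^+(z)$ tends to a nilpotent element, so this sum tends to $0$. Identify $\ft$ with its dual. Strictness gives $\nabla_i(\exp\phi)=\lambda_i(\omega_i+o(1))$. Hence $c_i^+\lambda_i\to0$ for each $i$, and all exponents of $c_i^+$ exceed $-\nu_i^-$. Likewise, all exponents of $c_i^-$ are less than $-\nu_i^+$. Therefore $c_i=0$.
\end{proof}

\subsection{Realizing the data}

\begin{proposition}\label{prop:strict}
Every admissible datum with the strict slopes $\nu^\pm$ is realized in $X$.
\end{proposition}

\begin{proof}
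These data form the space $Y=\ft_\R^2\times\R_{\geq0}^d$, where $d=\sum_i(\nu_i^+-\nu_i^--1)$. Note that $\dim Y=\dim\mathcal A$. Let $Y^\circ$ be the interior of $Y$, and let $R\subseteq Y$ be the set of data realized in $X$. Since $Y^\circ$ is connected and dense, it suffices to prove three statements.

\emph{$R$ is closed.} Let $D_n\in R$ tend to $D\in Y$. Use the models with one term in each sum and with $\tilde H_i(0)=0$. They converge to a model of $D$. By strictness, $\tilde H_i^{(n)}\to\pm\infty$ as $r\to\pm\infty$, uniformly in $n$. So the integrands in the errors vanish outside a fixed interval, and they are uniformly bounded on it. Lemma \ref{lem:limit} gives $D\in R$.

\emph{$R\cap Y^\circ$ is open.} Let $g$ realize a point of $Y^\circ$. By Lemmas \ref{lem:open} and \ref{lem:cell}, some open neighbourhood of $\chi(g)$ in $\mathcal A$ lies in $\chi(X)$ and consists of Harnack spectra with slopes $\nu^\pm$. On it, $\mathcal D$ is continuous by Lemmas \ref{lem:cell} and \ref{lem:basic}(4), and injective by Proposition \ref{prop:comp}. Its image is open by invariance of domain.

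\emph{$R\cap Y^\circ$ is nonempty.} Let $g\in X^\circ$. By Lemma \ref{lem:cell} and Theorem \ref{thm:roots}, $P_i(g)$ has $\nu_i^+-\nu_i^-$ zeros, and their moduli are distinct. Define $t_n\in T_{>0}$ by $\alpha_j(t_n)=n$ for all $j\in I$. On $V_i$ we have $\omega_i(t_n)^{-1}t_ng\to\Pi_ig$. So for the loops $t_ng\in X^\circ$,
\[
F_i^{(n)}-\log\omega_i(t_n)\longrightarrow\log|P_i(g)|
\]
locally uniformly away from the zeros. Let $k\in\Z\cap(\nu_i^-,\nu_i^+)$. Choose $r$ such that $P_i(g)$ has exactly $k-\nu_i^-$ zeros with $|z|<e^r$ and none with $|z|=e^r$. Jensen's formula and the convexity of $M_i^{(n)}$ give $N_i^{(n)}(r)\to k$. Also $h_i^{(n)}(r)\to\infty$. By Lemma \ref{lem:basic}(2), for large $n$ we have $N_i^{(n)}=k$ near $r$, and so $S_{ik}>0$.
\end{proof}

\section{General slopes}\label{sec:general}

Finally, let $D=(\nu^\pm,\tau^\pm,(S_{ik}))$ be any admissible datum. We construct a good model of $D$ and use it to write $D$ as a limit of data with strict slopes.

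\subsection{A good model}

\begin{lemma}\label{lem:model}
$D$ has a model with the following properties.
\begin{enumerate}
\item If $l_i^\pm\neq0$, then $\tilde H_i$ is increasing for $\pm r\gg0$ and tends to $\pm\infty$.
\item If $l_i^+=0$, then $\tilde H_i=S_i+O(e^{-r})$ as $r\to\infty$.
\item If $l_i^-=0$, then $\tilde H_i=O(e^{r})$ as $r\to-\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every model has $\tilde h_i=l_i^\pm+O(e^{-|r|})$ as $r\to\pm\infty$, which gives (1). Either of (2) and (3) can be arranged by the choice of primitive. To obtain both, we need $\int_\R\tilde h_i\,dr=S_i$ for all $i$ in $J=\{i\mid l_i^+=l_i^-=0\}$.

Put $b=\nu^+-\nu^-$ and $r_j=(\tau_j^--\tau_j^+)/b_j$. Consider the model in which $\tilde\phi_j$ has two terms, with coefficients $b_j/2$ and positions $r_j\pm d_j$. For either sign, $\log|1\pm e^r|-\max(r,0)$ is integrable. A direct computation with $\max(r,0)$ then shows that passing from $d_j=0$ to a given $d_j$ changes $\Re\tilde\phi_j$, on either side of $\Sigma$, by a function with integral $\kappa_j=b_jd_j^2/2$. So for $i\in J$, the integral of $\tilde h_i$ changes by $\alpha_i(\kappa)$, where $\kappa=\sum\kappa_j\alpha_j^\vee$.

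Choose $\kappa\in\ft_\R$ with the required values $\alpha_i(\kappa)$ for $i\in J$. We have $\alpha_i(b)=0$ for $i\in J$, and all $b_j$ are positive. Adding a large multiple of $b$ therefore makes all $\kappa_j$ positive, and we can solve for the $d_j$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:class}}
By Proposition \ref{prop:comp}, it remains to realize $D$. Let $\tilde\phi$ be the model of Lemma \ref{lem:model}. Choose strict slopes $\hat\nu^\pm$ such that $\beta^+=\hat\nu^+-\nu^+$ and $\beta^-=\nu^--\hat\nu^-$ are strictly dominant. For large $n$ put
\[
\rho_i^+=\begin{cases}\tilde H_i(n)-S_i&\text{if }l_i^+\neq0,\\0&\text{if }l_i^+=0,\end{cases}
\qquad
\rho_i^-=\begin{cases}-\tilde H_i(-n)&\text{if }l_i^-\neq0,\\0&\text{if }l_i^-=0.\end{cases}
\]
These numbers are nonnegative. By admissibility, $\rho_i^\pm=0$ unless $\nu_i^\pm\in\Z$.

Let $D_n$ be the datum with slopes $\hat\nu^\pm$ and with $\tau^\pm-n\beta^\pm$ in place of $\tau^\pm$. Its area at $(i,k)$ is $S_{ik}$ for $\nu_i^-<k<\nu_i^+$, is $\rho_i^\pm$ for $k=\nu_i^\pm$, and is $0$ otherwise. By Proposition \ref{prop:strict}, $D_n$ is realized in the set $X$ attached to $\hat\nu^\pm$. It has the model
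\[
\tilde\phi_i^{(n)}=\tilde\phi_i+\beta_i^+\log(1+e^{-n}\zeta_i)+\beta_i^-\log(1+e^{-n}\zeta_i^{-1}),
\]
and these models tend to $\tilde\phi$. By Lemma \ref{lem:limit}, it suffices to bound their errors.

The error is unchanged if we shift a staircase and the corresponding primitive by the same constant. Shift the $i$-th staircase of $D_n$ down by $\rho_i^-$. It then agrees with that of $D$ on $(\nu_i^-,\nu_i^+)$. Its value at $\nu_i^+$ is $[S_i,S_i+\rho_i^+]$, and its value at $\hat\nu_i^+$ is $[S_i+\rho_i^+,\infty)$. Choose the primitive with $\tilde H_i^{(n)}(0)=\tilde H_i(0)$. With constants independent of $n$, we have
\begin{align*}
\tilde N_i^{(n)}&=\tilde N_i,&\tilde H_i^{(n)}&=\tilde H_i+O(e^{r-n})&&(0\leq r<n),\\
\tilde N_i^{(n)}&=\hat\nu_i^+,&\tilde H_i^{(n)}&=\tilde H_i+\tfrac12\alpha_i(\beta^+)(r-n)^2+O(1)&&(r>n).
\end{align*}

Fix a large $r_0$, and consider the integrand in the error on three ranges.
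\begin{itemize}
\item On $[0,r_0]$ it is uniformly bounded.
\item On $(r_0,n)$ we have $\tilde N_i=\nu_i^+$. By Lemma \ref{lem:model}, $\tilde H_i(r)$ is within $O(e^{-r})$ of $[S_i,S_i+\rho_i^+]$. So the integrand is $O(e^{-r}+e^{r-n})$.
\item On $(n,\infty)$, Lemma \ref{lem:model} gives $\tilde H_i\geq S_i+\rho_i^+-O(1)$. So the integrand is bounded. Since $\alpha_i(\beta^+)>0$, it vanishes once $r-n$ exceeds a constant.
\end{itemize}
The range $r<0$ is symmetric. Hence the errors are bounded, and $D$ is realized in $X\subseteq LG_{\geq0}$. \qed

\end{document}
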